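\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\g}{\mathfrak g}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\stmt}[2]{\par\medskip\noindent{\bf #1.} {\it #2}\par\medskip}
\newcommand{\sub}[1]{\par\bigskip\noindent{\it #1}\par\smallskip\noindent}
\newcommand{\pf}{\noindent{\it Proof}. }
\newcommand{\qed}{\hfill$\square$\par\medskip}

\title{\bf Divergence theorems for gauge groups and the irreducibility of the energy representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}. Let $G$ be a compact semisimple Lie group and $M$ a Riemannian manifold. The energy representation of $C_c^\infty(M,G)$ has been known since 1981 to be irreducible when $\dim M\ge3$. For surfaces, irreducibility has been known only under a restriction on the coupling constant. We remove this restriction. The proof rests on the construction of admissible vector fields tangent to the gauge orbits, and it also covers arbitrary principal bundles and degenerate metrics. In dimension one, we show that the energy representation of the based path group generates a factor of type III$_1$.

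\section{Introduction}

Let $M$ be a Riemannian manifold of dimension $d$ and $\rho$ a smooth positive function on $M$. Let $G\neq\{1\}$ be a compact connected semisimple Lie group, with an invariant inner product on its Lie algebra $\g$. Write $H$ for the real Hilbert space of $\g$-valued 1-forms that are square integrable against $\rho\,d{\rm vol}$. The gauge group $\G=C_c^\infty(M,G)$ acts on $H$ by the Euclidean motions
\[
g\cdot u=\Ad_gu+b(g),\qquad b(g)=dg\,g^{-1}.\tag{1.1}
\]
Let $w$ be {\it white noise} on $H$, that is, a centred Gaussian family with $E[w(h)w(h')]=\langle h,h'\rangle$. We denote the underlying probability measure by $\gamma$ and assume that $w$ generates the $\sigma$-field. In the complex space $L^2(\gamma)$, with inner product $(\Phi,\Psi)=E[\Phi\bar\Psi]$, the vectors
\[
e_u=\exp\big(w(u)-\|u\|_H^2\big),\qquad u\in H,
\]
span a dense subspace and satisfy
\[
(e_u,e_v)=\exp\big(-\tfrac12\|u-v\|_H^2\big).\tag{1.2}
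\]
Every Euclidean motion of $H$ therefore induces a unitary operator.

\stmt{Definition 1.1}{The energy representation of $\G$ is the unitary representation $U$ on $L^2(\gamma)$ given by $U(g)e_u=e_{g\cdot u}$.}

This representation was introduced by Ismagilov [14], Vershik, Gelfand \& Graev [17] and Albeverio \& H\o egh-Krohn [2]. The basic problem is to decide when it is irreducible. Irreducibility was proved in [14] for $G=SU(2)$ and $d\ge5$, by Gelfand, Graev \& Vershik [13] for $d\ge4$, and by Albeverio, H\o egh-Krohn \& Testard [3] for $d\geq3$. For $d=2$, the results of [3] and of Wallach [18] require the roots of $\g$ to be sufficiently long in relation to $\rho$. These works restrict $U$ to maps into a maximal torus and show that certain spectral measures are mutually singular. On a surface, that argument depends on the size of the roots.

Driver \& Hall [12] showed in all dimensions that $U$ has no fixed vector. Shimada [16] asserted irreducibility for compact manifolds of any dimension, but this cannot hold as stated, since $U$ is reducible for $d=1$ (cf. [3], [4]). Later accounts are given in [1] and [5]. To our knowledge the two-dimensional problem has remained open. For $d=1$, Albeverio, H\o egh-Krohn, Testard \& Vershik [4] proved factoriality when $G=SU(2)$, with type III in the case of the real line.

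In this article we prove that {\it $U$ is irreducible whenever $d\ge2$, with no condition on the roots, the metric or the weight}. We also show that the based path group of any such $G$ generates a factor of type III$_1$. We work with the following notion, in the terminology of Bell [6].

\stmt{Definition 1.2}{A vector field $\eta$ on the Gaussian space, i.e. a derivation of the algebra of test functions, is admissible if there is $\Div(\eta)\in L^1(\gamma)$ with $E[\eta\Phi]=E[\Phi\Div(\eta)]$ for all test functions $\Phi$.}

Our method resembles Bell's treatment of degenerate diffusions [6], which builds on Driver's use of the rotation invariance of Wiener measure [11]. Bell fixes an auxiliary family $\{V_I\}$ and forms vector fields $\sum h_IV_I$ with random coefficients. He splits their lifts to Wiener space into a tensorial part and a skew-symmetric part. The skew-symmetric part enters the divergence only through an It\^o correction term, and the coefficients can be adjusted to give a prescribed divergence [6, Theorem 3.2].

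By (1.1), an infinitesimal gauge transformation is likewise the sum of a translation and a skew-symmetric term. The system is degenerate, because only translations by exact forms occur. However, if the coefficients $h_I$ are linear in $w$, then the skew-symmetric terms produce a correction which is tensorial and can be made equal to any given 1-form. The non-tensorial terms collect in the second Wiener chaos. For $d\ge2$ there is no time variable with which to solve for the coefficients as in [6]. We use instead the classical fact that points have zero capacity, which allows the second chaos term to be made arbitrarily small.

Section 2 sets up the notation and constructs the auxiliary family (Lemma 2.3). This construction is where the hypotheses on $d$ and $\g$ enter.

Section 3 treats $d\ge2$. Theorem 3.1 is the divergence theorem. It implies that the gauge group acts ergodically on white noise (Corollary 3.2). Theorem 3.3 is a second order version, which recovers the multiplication operators $w(\omega)$ from the representation. Together these give the main result, Theorem 3.4. Theorem 3.5 classifies the representations up to equivalence.

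Section 4 treats the path group. There the It\^o map is available, and we lift the left and right translations through it to prove factoriality (Theorem 4.1) and to compute the type (Theorem 4.3).

\section{Background material}

\sub{2.A Gaussian formulae}
Let $H$ be a real separable Hilbert space, $\D$ a dense subspace and $w$ white noise on $H$. For $u\in H$ put
\[
w_u(h)=w(h)-2\langle u,h\rangle,\qquad
Q_u(h\otimes h')=w_u(h)w_u(h')-\langle h,h'\rangle,
\]
and extend $Q_u$ linearly to finite sums of tensors. The next lemma collects the density of exponentials, the Cameron--Martin theorem and the formula for the norm in the second chaos (see [15]).

\stmt{Lemma 2.1}{(i) The vectors $e_u$, $u\in\D$, span a dense subspace of $L^p(\gamma)$ for $1\le p<\infty$.

(ii) Under the probability measure $e_u^2\gamma$, the family $w_u$ is white noise on $H$.

(iii) For every finite sum of tensors $A$, we have $\|Q_u(A)e_u\|_{L^2}\le\sqrt2\,\|A\|_{H\otimes H}$.}

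As {\it test functions} we take the algebra $\mathcal S$ generated by $w(h)$ and $e^{w(h)}$, $h\in\D$.

\sub{2.B The gauge group and its vector fields}
We shall work in greater generality than in Section 1. Let $M$ be a second countable $d$-manifold with a smooth positive measure $m$. Let $P$ be a principal $G$-bundle over $M$, with adjoint bundle $\g_P$, and let $\G$ be its group of smooth compactly supported gauge transformations. Denote by $\mathcal L$ and $\D$ the smooth compactly supported sections of $\g_P$ and of $T^*M\otimes\g_P$ respectively.

Let $q$ be a measurable, locally bounded field of nonnegative, symmetric, $\Ad$-invariant bilinear forms on $T^*M\otimes\g_P$. No nondegeneracy is assumed. Define $H$ as the completion of $\D$, modulo null vectors, for
\[
\langle u,v\rangle=\int_Mq(u,v)\,dm .
\]
Then $\Ad_g$ is orthogonal for $g\in\G$, and
\[
\langle[\phi,u],v\rangle=-\langle u,[\phi,v]\rangle,\qquad\phi\in\mathcal L,\ u,v\in\D.\tag{2.1}
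\]

Fix a smooth connection on $P$, written locally as $\nabla=d+[\Gamma,\cdot\,]$. The expression
\[
b(g)=dg\,g^{-1}+\Gamma-\Ad_g\Gamma
\]
defines an element of $\D$, and $b(gg')=b(g)+\Ad_gb(g')$. We define $g\cdot u$ and $U=U^{q,\nabla}$ as before. For any smooth $\g_P$-valued 1-form $u$, the formula
\[
\nabla^u\phi=\nabla\phi+[\phi,u]
\]
gives another connection.

If $\Phi$ is a measurable function of $w$, let $\Phi^g$ be the result of replacing each $w(h)$ by $w_{b(g)}(\Ad_gh)$. Then
\[
U(g)\Phi=e_{b(g)}\Phi^g.\tag{2.2}
\]
Indeed, the right side is an isometry by Lemma 2.1(ii), and it sends $e_u$ to $e_{g\cdot u}$. We call $\Phi$ {\it gauge invariant} if $\Phi^g=\Phi$ a.s. for each $g\in\G$.

Let $\phi\in\mathcal L$ and $\Phi\in\mathcal S$. The curve $t\mapsto\Phi^{\exp t\phi}$ is differentiable in every $L^p$, $p<\infty$. Its derivative at zero is $V_\phi\Phi\in\mathcal S$, where the vector field $V_\phi$ is determined by the chain rule and
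\[
V_\phi w(h)=w([\phi,h])-2\langle\nabla\phi,h\rangle.\tag{2.3}
\]
The two terms are the skew-symmetric part and the translation part. By (2.2), the derivative of $U(\exp t\phi)\Phi$ at zero is
\[
J_\phi\Phi=V_\phi\Phi+w(\nabla\phi)\Phi\in\mathcal S .
\]
Suppose that a bounded operator $T$ intertwines $U$ with another such representation $U'$. Differentiating $(TU(g)\Phi,U'(g)\Psi)=(T\Phi,\Psi)$ along $g=\exp t\phi$ gives, for test functions $\Phi$ and $\Psi$,
\[
(TJ_\phi\Phi,\Psi)=-(T\Phi,J'_\phi\Psi).\tag{2.4}
\]

\stmt{Lemma 2.2}{Let $\phi\in\mathcal L$, $h\in\mathcal S$ and $u,\theta\in\D$.

(i) The vector field $hV_\phi$ is admissible and $\Div(hV_\phi)=-V_\phi h-2w(\nabla\phi)h$.

(ii) If $F$ is bounded and gauge invariant, then $E[F\Div(hV_\phi)]=0$.

(iii) We have
\[
J_\phi e_u=w_u(\nabla^u\phi)e_u,\qquad
V_\phi w_u(\theta)=w_u([\phi,\theta])-2\langle\nabla^u\phi,\theta\rangle.\tag{2.5}
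\]}

\pf By (2.2), multiplication by a bounded gauge invariant $F$ commutes with $U$. Taking $\Phi=h$ and $\Psi=1$ in (2.4), we obtain
\[
E\big[F\big(V_\phi h+2w(\nabla\phi)h\big)\big]=0 .
\]
With $F=1$ and $h\Phi$ in place of $h$, this is (i). For general $F$ it is then (ii).

By (2.3),
\[
J_\phi e_u=\big(w([\phi,u])-2\langle\nabla\phi,u\rangle+w(\nabla\phi)\big)e_u .
\]
Since $\langle[\phi,u],u\rangle=0$, this is the first formula in (2.5). The second follows from (2.3) and the identity $w([\phi,\theta])=w_u([\phi,\theta])-2\langle[\phi,u],\theta\rangle$, which is a consequence of (2.1). \qed

\sub{2.C The auxiliary family}
In the following lemma the dependence of the family on $N$ is suppressed.

\stmt{Lemma 2.3}{Suppose $d\ge2$ and let $\omega\in\D$. For each $N\geq1$ there is a finite family $\phi_I,\psi_I\in\mathcal L$, $\theta_I\in\D$ such that, for every smooth connection $\nabla$ on $P$,
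\[
\sum_I\phi_I(x)\otimes\psi_I(x)=0\quad\hbox{for all }x\in M,\tag{2.6}
\]
\[
\sum_I[\phi_I,\nabla\psi_I]=\sum_I[\psi_I,\nabla\phi_I]=\sum_I[\theta_I,\psi_I]=\omega,\tag{2.7}
\]
and, as $N\to\infty$,
\[
\Big\|\sum_I\nabla\phi_I\otimes\nabla\psi_I\Big\|_{H\otimes H}
+\Big\|\sum_I\theta_I\otimes\nabla\psi_I\Big\|_{H\otimes H}\longrightarrow0.\tag{2.8}
\]}

\pf Families for two forms can be concatenated to give a family for their sum. By a partition of unity and the equality $\g=[\g,\g]$, we may therefore assume
\[
\omega=f\,dx_j\otimes[X,Y].
\]
Here $X,Y\in\g$, $f\in C_c^\infty(O)$, and $O\subset(-\pi,\pi)^d$ is a chart over which $P$ is trivial. Choose $\chi\in C_c^\infty(O)$ equal to 1 on the support of $f$.

With sums over $k\in{\bf Z}^d$, $0<|k|\le N$, define
\[
\sigma_N=\sum_k\frac{k_j^2}{|k|^4}=\frac1d\sum_k\frac1{|k|^2},\qquad
s(z)=\frac1{\sigma_N}\sum_k\frac{k_j}{|k|^4}\sin(k\cdot z).
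\]
Since $d\ge2$, we have $\sigma_N\to\infty$. Clearly $s(0)=0$, and the symmetries of the lattice give $\partial_is(0)=\delta_{ij}$. By Parseval's identity,
\[
\int_{[-\pi,\pi]^d}\big(|s|^2+|Ds|^2+|D^2s|^2\big)dz
\le\frac C{\sigma_N^2}\sum_k\frac{k_j^2}{|k|^8}|k|^4=\frac C{\sigma_N}.\tag{2.9}
\]

Let $\psi_I$ run through the sections $\chi(y)\sin(k\cdot y)Y$ and $\chi(y)\cos(k\cdot y)Y$. The addition formulae for sine and cosine provide $\phi_I$ and $\theta_I$, supported in the support of $f$, such that
\[
\sum_I\phi_I(x)\otimes\psi_I(y)=f(x)\chi(y)\,s(y-x)\,X\otimes Y,\tag{2.10}
\]
\[
\sum_I\theta_I(x)\otimes\psi_I(y)=f(x)\chi(y)\,\partial_js(y-x)\,(dx_j\otimes X)\otimes Y.\tag{2.11}
\]
Setting $y=x$ gives (2.6) and $\sum[\theta_I,\psi_I]=\omega$. By (2.6), the terms containing $\Gamma$ cancel in $\sum[\phi_I,\nabla\psi_I]$. Differentiating (2.10) in $y$ at $y=x$ shows that this sum equals $\omega$. Applying $\nabla$ to $\sum[\phi_I,\psi_I]=0$ gives the remaining equality in (2.7).

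The first tensor in (2.8) is obtained from (2.10) by applying $\nabla$ in each variable. The second is obtained from (2.11) by applying $\nabla$ in $y$. Both kernels are supported in a fixed compact subset of $O\times O$ and are bounded by
\[
C\big(|s|+|Ds|+|D^2s|\big)(y-x),
\]
where $C$ does not depend on $N$. Since $q$ is locally bounded, their norms in $H\otimes H$ are at most a constant times their Euclidean $L^2(dx\,dy)$ norms. By (2.9) and the periodicity of $s$, these are $O(\sigma_N^{-1/2})$. \qed

\section{Divergence theorems and irreducibility}

Throughout this section $d\ge2$ and the setting is that of Section 2.B.

\sub{3.A A divergence theorem}
The derivative $D_\omega$ in a constant direction $\omega\in\D$ satisfies $\Div(e_u^2D_\omega)=e_u^2w_u(\omega)$. In general $D_\omega$ is not tangent to the gauge orbits. We show that this divergence can nevertheless be approximated using tangent vector fields.

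\stmt{Theorem 3.1}{Let $u,\omega\in\D$. With the family of Lemma 2.3, define
\[
\eta_N=\sum_Ih_IV_{\psi_I},\qquad h_I=e_u^2\,w_u(\theta_I).
\]
Then $\eta_N$ is admissible and $\Div(\eta_N)\to e_u^2w_u(\omega)$ in $L^1(\gamma)$.}

\pf Admissibility follows from Lemma 2.2(i). By that formula and (2.5),
\[
\Div(e_u^2V_\psi)=-2e_uJ_\psi e_u=-2e_u^2\,w_u(\nabla^u\psi).\tag{3.1}
\]
Inserting the coefficient $w_u(\theta)$ and using (2.5) again, we have
\begin{align*}
\Div\big(e_u^2w_u(\theta)V_\psi\big)
&=w_u(\theta)\Div(e_u^2V_\psi)-e_u^2\,V_\psi w_u(\theta)\\
&=e_u^2\big\{w_u([\theta,\psi])-2Q_u(\theta\otimes\nabla^u\psi)\big\}.
\end{align*}
The first term in braces is the tensorial correction due to the skew-symmetric part of $V_\psi$. Summing over $I$ and using (2.7) gives
\[
\Div(\eta_N)=e_u^2w_u(\omega)-2e_u^2\,Q_u\Big(\sum_I\theta_I\otimes\nabla^u\psi_I\Big).
\]
By the Cauchy--Schwarz inequality and Lemma 2.1(iii), the last term has $L^1$ norm at most $2\sqrt2\,\|\sum\theta_I\otimes\nabla^u\psi_I\|_{H\otimes H}$. This tends to zero by (2.8), applied to the connection $\nabla^u$. \qed

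\stmt{Corollary 3.2}{Every gauge invariant measurable function of $w$ is almost surely constant.}

\pf By truncation we may assume that the function $F$ is bounded. Lemma 2.2(ii) and Theorem 3.1 give $E[Fe_u^2w_u(\omega)]=0$ for all $u,\omega\in\D$. Hence
\[
\frac d{dt}E[Fe_{tu}^2]=2E[Fe_{tu}^2w_{tu}(u)]=0 .
\]
It follows that $F-E[F]$ is orthogonal to $e_u^2$, which is a multiple of $e_{2u}$. Now apply Lemma 2.1(i). \qed

\sub{3.B Irreducibility}
The coefficients $h_I$ above are multiplication operators, and we do not yet know that these belong to the algebra generated by $U$. To prove that they do, we repeat the computation with the generators $J_{\phi_I}$ as coefficients.

\stmt{Theorem 3.3}{Let $\omega\in\D$. With the family of Lemma 2.3, put $c_N=\sum_I\langle\nabla\phi_I,\nabla\psi_I\rangle$ and
\[
L_N=c_N+\sum_IJ_{\phi_I}J_{\psi_I},\qquad L_N^\dagger=c_N+\sum_IJ_{\psi_I}J_{\phi_I}.
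\]
Then for every $u\in\D$, both $L_Ne_u$ and $L_N^\dagger e_u$ converge to $w(\omega)e_u$ in $L^2(\gamma)$.}

\pf Since $J_\phi(h\Phi)=(V_\phi h)\Phi+hJ_\phi\Phi$, formulae (2.5) give
\[
J_\phi J_\psi e_u=\Big\{w_u([\phi,\nabla^u\psi])-\langle\nabla^u\phi,\nabla^u\psi\rangle
+Q_u(\nabla^u\phi\otimes\nabla^u\psi)\Big\}e_u.\tag{3.2}
\]
We sum this over the pairs $(\phi_I,\psi_I)$. By (2.7), the first terms add up to $w_u(\omega)$. For the second terms, (2.1) gives
\[
\langle\nabla^u\phi,\nabla^u\psi\rangle=\langle\nabla\phi,\nabla\psi\rangle
-\big\langle u,[\phi,\nabla\psi]+[\psi,\nabla\phi]\big\rangle+\langle[\phi,u],[\psi,u]\rangle .
\]
The integrand of the last term is bilinear in $(\phi(x),\psi(x))$, so its sum vanishes by (2.6). Thus, by (2.7),
\[
\sum_I\langle\nabla^u\phi_I,\nabla^u\psi_I\rangle=c_N-2\langle u,\omega\rangle.\tag{3.3}
\]
As $w_u(\omega)+2\langle u,\omega\rangle=w(\omega)$, we arrive at
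\[
L_Ne_u=w(\omega)e_u+Q_u\Big(\sum_I\nabla^u\phi_I\otimes\nabla^u\psi_I\Big)e_u.\tag{3.4}
\]
The same computation, with $\phi_I$ and $\psi_I$ interchanged, gives the same expression for $L_N^\dagger e_u$. The last term of (3.4) tends to zero by Lemma 2.1(iii) and (2.8). \qed

\stmt{Theorem 3.4}{If $\dim M\ge2$ and $G$ is compact, connected and semisimple, then the energy representation $U^{q,\nabla}$ is irreducible, for every $P$, $q$ and $\nabla$.}

\pf Let $T$ be a bounded operator commuting with $U$, and let $u,v,\omega\in\D$. Two applications of (2.4) give $(TL_Ne_u,e_v)=(Te_u,L_N^\dagger e_v)$. By Theorem 3.3,
\[
\big(T(w(\omega)e_u),e_v\big)=\big(Te_u,w(\omega)e_v\big).\tag{3.5}
\]
Consequently the function
\[
t\mapsto\big(Te^{w(tu)},e^{w(v+(1-t)u)}\big)
\]
has derivative zero. Put $F=Te_0$, where $e_0$ is the constant function 1. Comparing $t=1$ with $t=0$ gives
\[
E\big[\big(Te^{w(u)}-Fe^{w(u)}\big)e^{w(v)}\big]=0 .
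\]
The function in the inner parentheses lies in $L^{3/2}$, so it vanishes by Lemma 2.1(i) with $p=3$.

Thus $T\Phi=F\Phi$ on a dense subspace of $L^2$. Passing to almost surely convergent subsequences extends this to all $\Phi\in L^2$, and then $|F|\le\|T\|$ a.s. By (2.2), the relation $U(g)Te_0=TU(g)e_0$ says that $F^g=F$. Corollary 3.2 shows that $F$ is constant. Hence $T$ is a scalar. \qed

\noindent{\bf Remarks}

\smallskip\noindent 1. The theorem applies to $q(u,u)=\sum_i|u(X_i)|^2$, where $X_1,\dots,X_n$ are any smooth vector fields on $M$. Neither H\"ormander's condition nor constant rank is needed.

\smallskip\noindent 2. Semisimplicity cannot be dropped. If $\g$ has a centre, translation by a form with central values commutes with the action (1.1).

\smallskip\noindent 3. By Corollary 3.2, a white noise connection on a surface has no nonconstant measurable gauge invariant observable, however weak the noise. In particular, any measurable and gauge invariant definition of its Wilson loops gives constants.

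\sub{3.C Equivalence of representations}
We keep $M$, $m$ and $P$ fixed and vary the other data. Any second connection has the form $\nabla'=\nabla^\alpha$, where $\alpha$ is smooth but need not have compact support. For earlier inequivalence theorems, see [13] and [18].

\stmt{Theorem 3.5}{The representations $U=U^{q,\nabla}$ and $U'=U^{q',\nabla^\alpha}$ are unitarily equivalent if and only if $q=q'$ almost everywhere and $\int_Mq(\alpha,\alpha)\,dm<\infty$.}

\pf If the conditions hold, then $\alpha$ defines an element of $H$, and the action associated with $\nabla^\alpha$ is $u\mapsto g\cdot(u+\alpha)-\alpha$. The unitary map $e_u\mapsto e_{u-\alpha}$ therefore intertwines $U$ with $U'$.

Conversely, let $T$ be unitary with $TU=U'T$. In a trivializing chart, put
\[
g_n=\exp\big(n^{-1}f(x)\sin(n\xi\cdot x)X\big),
\]
where $f$ is smooth with compact support, $\xi\ne0$ and $X\in\g$. Then $g_n\to1$ uniformly and $b(g_n)=f\cos(n\xi\cdot x)\,\xi\otimes X+O(1/n)$. By (1.2) and the Riemann--Lebesgue lemma, $U(g_n)$ converges weakly to the scalar
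\[
\exp\Big(-\frac14\int f^2\,q(\xi\otimes X,\xi\otimes X)\,dm\Big).
\]
The same holds for $U'$ with $q'$, and the two scalars must agree. Hence, almost everywhere, the quadratic forms of $q$ and $q'$ agree on all tensors $\xi\otimes X$. Every invariant bilinear form on $\g$ is symmetric, so $q(\xi\otimes X,\xi'\otimes Y)$ is symmetric in $X,Y$ and therefore also in $\xi,\xi'$. The same is true of $q'$, and polarization gives $q=q'$ a.e.

Now apply Theorem 3.3 to both representations, with the same family. The proof of (3.3) is valid with $u=\alpha$, and shows that $c_N'=c_N-2\langle\alpha,\omega\rangle$, where $\langle\alpha,\omega\rangle=\int q(\alpha,\omega)dm$. Put $F=Te_0$. Using (2.4) as in the proof of (3.5), we obtain
\[
\big(T(w(\omega)),e_v\big)=\big(F,(w(\omega)+2\langle\alpha,\omega\rangle)e_v\big),\qquad v\in\D .
\]
By Lemma 2.1(i), $2\langle\alpha,\omega\rangle F=T(w(\omega))-w(\omega)F$. Since $\|F\|_{L^2}=1$, taking $L^1$ norms gives
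\[
|\langle\alpha,\omega\rangle|\le\|\omega\|_H/\|F\|_{L^1}.
\]
Choose $\omega=\chi\alpha$ with $\chi\in C_c^\infty(M)$ and $0\le\chi\le1$. We find $\int\chi\,q(\alpha,\alpha)dm\le\|F\|_{L^1}^{-2}$, and we let $\chi$ increase to 1. \qed

\noindent{\bf Example 3.6.} Let $M={\bf R}^2/2\pi{\bf Z}^2$ be the flat torus with any constant weight $\rho$, let $G=SU(2)$, and let $X,Y\in\g$ be orthogonal. No cutoffs are needed in Lemma 2.3, and $c_N=0$. Theorem 3.3 becomes
\[
w(dx_1\otimes[X,Y])=\lim_{N\to\infty}\frac1{\sigma_N}\sum_{0<|k|\le N}\frac{k_1}{|k|^4}
\big(J_{X\cos k\cdot x}J_{Y\sin k\cdot x}-J_{X\sin k\cdot x}J_{Y\cos k\cdot x}\big).
\]
On each vector $e_u$, $u\in\D$, the error is $O((\log N)^{-1/2})$. The weight $\rho$ affects only the constant in this estimate, which explains why no threshold appears.

\section{The path group}

We now take $\G$ to be the group of smooth paths $g:[0,1]\to G$ with $g(0)=1$, and $b(g)=\dot gg^{-1}$. Here $H=L^2([0,1],\g)$, the space $\D$ consists of the smooth paths in $\g$, and $\mathcal L$ consists of those that vanish at 0. The formulae of Sections 2.A and 2.B are unchanged. The noise is given by a Brownian motion $w_t$ in $\g$, with $w(u)=\int_0^1(u,dw)_\g$. Let $\M$ be the von Neumann algebra generated by $U(\G)$.

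We regard $G$ as a group of orthogonal matrices. Following [2] (see also [1]), consider the It\^o map $w\mapsto x$ defined by
\[
dx_t=\tfrac12(\circ\,dw_t)\,x_t,\qquad x_0=1.\tag{4.1}
\]
Since $(\circ\,d\Ad_x)\Ad_x^{-1}=\frac12\ad(dw)$ and $\ad$ is injective, the processes $w$, $x$ and $\Ad_x$ generate the same $\sigma$-field.

For $g,h\in\G$, the product rule shows that $g^{-1}xh$ solves (4.1) with $w$ replaced by
\[
\int_0^\cdot\Ad_g^{-1}(dw-2r\,dt),\qquad r=b(g)-\Ad_xb(h).\tag{4.2}
\]
Thus a two-sided translation lifts to an adapted shift followed by a rotation. Write
\[
R(r)=\exp\Big(\int_0^1(r,dw)_\g-\int_0^1|r|^2dt\Big).
\]
By Girsanov's theorem and rotation invariance, the process (4.2) is a Brownian motion under $R(r)^2\gamma$. Hence
\[
\Pi(g,h)\Phi(x)=R(r)\,\Phi(g^{-1}xh)\tag{4.3}
\]
is an isometry of $L^2(\gamma)$. For an invertible transformation, the positive multiplier that produces an isometry is unique. It follows that $\Pi$ is a unitary representation of $\G\times\G$. By (2.2), $\Pi(g,1)=U(g)$, and so $\Pi(1,h)$ lies in the commutant $\M'$.

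The vector $e_0$ is cyclic for $\M$, because $U(g)e_0=e_{b(g)}$ and $b$ maps $\G$ onto $\D$. The process $x^{-1}$ solves (4.1) with $w$ replaced by $-\int\Ad_x^{-1}\circ dw$. This is a Brownian motion, since its It\^o correction involves only the brackets $[X_i,X_i]=0$ for an orthonormal basis $X_i$ of $\g$. Inversion therefore defines a unitary operator, which exchanges $\Pi(g,1)$ and $\Pi(1,g)$. Thus $e_0$ is also cyclic for $\M'$, i.e. separating for $\M$.

\stmt{Theorem 4.1}{The representation $\Pi$ is irreducible. Consequently $\M$ is a factor.}

\pf Let $f$ be a smooth real function and $X,Y\in\g$. Put $f_n(t)=n^{-1}f(t)\sin nt$, $g_n=\exp(f_nX)$ and $h_n=\exp(f_nY)$. The corresponding processes in (4.2) are $r_n=\dot f_n(X-\Ad_xY)$, and they are uniformly bounded.

Let $Z(r)=R(r)\exp(\frac12\int|r|^2dt)$ be the stochastic exponential. For $u\in\D$,
\[
E[Z(r_n)Z(u)]=E\Big[Z(r_n+u)\exp\int_0^1(r_n,u)_\g\,dt\Big]\longrightarrow1 .
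\]
Indeed, $Z(r_n+u)$ has mean 1 and is bounded in $L^2$, while the integral tends boundedly to zero by the Riemann--Lebesgue lemma. So $Z(r_n)\to1$ weakly in $L^2$. Also, almost surely, $g_n^{-1}xh_n\to x$ uniformly and
\[
\int_0^1|r_n|^2dt\longrightarrow\frac12\int_0^1f^2|X-\Ad_xY|^2dt .
\]
Testing (4.3) on bounded continuous functions of $x$, we see that $\Pi(g_n,h_n)$ converges weakly to multiplication by
\[
\exp\Big(-\frac14\int_0^1f^2|X-\Ad_xY|^2dt\Big).
\]
These functions generate the $\sigma$-field of $\Ad_x$. The von Neumann algebra of $\Pi$ therefore contains the maximal abelian algebra $L^\infty(\gamma)$. Hence an operator commuting with $\Pi$ is multiplication by a bounded gauge invariant function $F$.

Given $u,\omega\in\D$, solve the linear equation $\dot\psi+[\psi,u]=\omega$ with $\psi(0)=0$. By (3.1), $\Div(e_u^2V_\psi)=-2e_u^2w_u(\omega)$. The proof of Corollary 3.2 now shows that $F$ is constant. Thus $\Pi$ is irreducible. Finally, an element of the centre of $\M$ commutes with both $\Pi(g,1)$ and $\Pi(1,h)$, so it is a scalar. \qed

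To find the type, we magnify a neighbourhood of $t=0$. Let $\mathcal K$ be the space of $\phi\in\mathcal L$ such that $\dot\phi$ has compact support in $(0,1)$. Let $g\in\G$ be equal to 1 near both endpoints, and put $\beta=b(g)$. For $\phi\in\mathcal K$,
\[
d\big(\Ad_g^{-1}(w-2\phi)\big)=\Ad_g^{-1}(dw-2r^\phi dt),\qquad
r^\phi=\dot\phi+[\phi-\tfrac12w,\beta].
\]
Girsanov's theorem applies to this drift, which has linear growth. So
\[
\Phi(w)\mapsto R(r^\phi)\,\Phi\big(\Ad_g^{-1}(w-2\phi)\big)\tag{4.4}
\]
is unitary. We call this operator $W_\phi$ when $g=1$, and $K_g$ when $\phi=0$. Then $W_\phi e_u=e_{u+\dot\phi}$. By uniqueness of the multiplier, the operator (4.4) equals
\[
W_\phi K_g=K_gW_{\Ad_g^{-1}\phi}.\tag{4.5}
\]

From now on, put $g_n(t)=g(nt\wedge1)$. We say that a sequence $h_n\in\G$ has {\it profile} $\phi\in\mathcal K$ if $h_n$ is constant on $[1/n,1]$ and
\[
h_n(s/n)=1+n^{-1/2}\phi(s)+O(n^{-1})\quad\hbox{in }C^1([0,1]).
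\]
An example is $h_n(t)=\exp(n^{-1/2}\phi(nt\wedge1))$. Profiles add under multiplication and change sign under inversion. The sequence $g_n^{-1}h_ng_n$ has profile $\Ad_g^{-1}\phi$.

\stmt{Lemma 4.2}{If $h_n$ and $k_n$ have profiles $\phi$ and $\psi$, then $\Pi(h_ng_n,k_ng_n)$ converges weakly to the scalar $(W_{\phi-\psi}K_ge_0,e_0)$.}

\pf The process $r_n=b(h_ng_n)-\Ad_xb(k_ng_n)$ vanishes after time $1/n$. Let $w^n_s=\sqrt n\,w_{s/n}$. Uniformly in $s\in[0,1]$,
\[
b(h_ng_n)(s/n)=n\beta(s)+\sqrt n\,\big(\dot\phi+[\phi,\beta]\big)(s)+O(1),
\]
and similarly for $k_ng_n$. From (4.1),
\[
\Ad_{x_{s/n}}=1+\tfrac12n^{-1/2}\ad w_s^n+O(n^{-1})\quad\hbox{in }L^2(\gamma).
\]
The terms of order $n$ in $r_n$ cancel, leaving
\[
n^{-1/2}r_n(s/n)=\dot\phi-\dot\psi+[\phi-\psi-\tfrac12w^n,\beta]+O(n^{-1/2})\quad\hbox{in }L^2(\gamma).
\]
The main term is $r^{\phi-\psi}$ evaluated at $w^n$. Put $\Lambda=R(r^{\phi-\psi})=W_{\phi-\psi}K_ge_0$. By Brownian scaling and the It\^o isometry, $R(r_n)-\Lambda(w^n)\to0$ in probability. Both terms have $L^2$ norm 1, so the difference also tends to zero in $L^1$.

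Next, $(h_ng_n)^{-1}xk_ng_n\to x$ uniformly, almost surely. This is because $h_n,k_n\to1$ uniformly, $g_n=1$ after time $1/n$, and conjugation preserves the distance to 1. Hence, for bounded continuous functions $\Phi$ and $\Psi$ of $x$,
\[
\big(\Pi(h_ng_n,k_ng_n)\Phi,\Psi\big)=E\big[\Lambda(w^n)\,E[\Phi\bar\Psi\,|\,\mathcal F_{1/n}]\big]+o(1),
\]
where $\mathcal F_t$ is the Brownian filtration. By Blumenthal's zero-one law, the conditional expectation converges in $L^2$ to $(\Phi,\Psi)$. The limit is thus $E[\Lambda]\,(\Phi,\Psi)$. \qed

We use three standard facts about a factor $\M$ on a separable Hilbert space that has a cyclic and separating vector.

\smallskip\noindent(a) Every faithful normal state is given by a cyclic and separating unit vector $\xi$ [8, Section 2.5].

\smallskip\noindent(b) The modular operator $\Delta$ and the antiunitary modular conjugation $\Theta$ of $\xi$ satisfy $\Theta A^*\xi=\Delta^{1/2}A\xi$ for $A\in\M$, and $\Theta B^*\xi=\Delta^{-1/2}B\xi$ for $B\in\M'$ [8, Section 2.5].

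\smallskip\noindent(c) The intersection $S$ of the spectra of $\Delta$ over all faithful normal states is countable, unless $\M$ has type III$_1$ (Connes [9]).

\smallskip\noindent The detection of points of $S$ by pairs of operators from $\M$ and $\M'$, as in the next proof, is also due to Connes [9].

\stmt{Theorem 4.3}{For every compact connected semisimple $G\ne\{1\}$, the energy representation of the based path group generates a factor of type III$_1$.}

\pf Fix a nonconstant $g$ as above and put $\zeta=K_ge_0$. Let $a=\sum_ic_iW_{\phi_i}$ be a finite sum with $\phi_i\in\mathcal K$, and choose sequences $h_n^i$ with profiles $\phi_i$. Define
\[
A_n=\sum_ic_i\,\Pi(h_n^ig_n,1)\in\M,\qquad
B_n=\sum_ic_i\,\Pi\big(1,(h_n^ig_n)^{-1}\big)\in\M'.
\]
By Lemma 4.2,
\[
B_n^*A_n=A_nB_n^*=\sum_{i,j}c_i\bar c_j\,\Pi(h_n^ig_n,h_n^jg_n)\longrightarrow(a\zeta,ae_0)
\]
weakly. The case $g=1$ of the lemma, together with the rules for profiles and (4.5), gives the weak limits
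\[
A_nA_n^*,\ B_n^*B_n\longrightarrow\sum_{i,j}c_i\bar c_j(W_{\phi_i-\phi_j}e_0,e_0)=\|ae_0\|^2,
\]
\[
A_n^*A_n,\ B_nB_n^*\longrightarrow\sum_{i,j}c_i\bar c_j(W_{\Ad_g^{-1}(\phi_i-\phi_j)}e_0,e_0)=\|a\zeta\|^2 .
\]
It follows that for every unit vector $\xi$ and every $\mu\in{\bf C}$, we have $\|A_n\xi\|\to\|a\zeta\|$ and
\[
\lim_n\|(A_n-\mu B_n)\xi\|=\lim_n\|(\mu A_n^*-B_n^*)\xi\|=\|a(\zeta-\mu e_0)\|.\tag{4.6}
\]

By (1.2), there is a unitary operator on $L^2(\gamma)$ that sends $e_u$ to $e^{iw(u)}$. It turns $W_\phi$ into multiplication by $e^{iw(\dot\phi)}$. Let $z$ be the image of $\zeta$, and let $\mu\neq0$ belong to the essential range of $z$. The operators $a$ become trigonometric polynomials, which are dense in $L^2((1+|z|^2)\gamma)$. Given $\epsilon>0$, we approximate the indicator of $\{|z-\mu|<\delta\}$, with $\delta$ small, to find $a$ such that $\|a(\zeta-\mu e_0)\|<\epsilon\|a\zeta\|$.

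Let $\xi$ be any cyclic and separating unit vector. Taking $n$ large in (4.6) and rescaling, we obtain $A\in\M$ and $B\in\M'$ with
\[
\|A\xi\|=1,\qquad\|(A-\mu B)\xi\|\le\epsilon,\qquad\|(\mu A^*-B^*)\xi\|\le\epsilon .
\]
By (b), the last inequality reads $\|\bar\mu\Delta^{1/2}A\xi-\Delta^{-1/2}B\xi\|\le\epsilon$. Apply the contraction $\Delta^{1/2}(1+\Delta)^{-1}$, multiply by $\mu$, and use the middle inequality. This gives
\[
\big\|(|\mu|^2\Delta-1)(1+\Delta)^{-1}A\xi\big\|\le(1+|\mu|)\epsilon .
\]
As $\epsilon$ is arbitrary, $|\mu|^{-2}$ lies in the spectrum of $\Delta$. By (a), $|\mu|^{-2}\in S$.

In view of (c), it remains to show that the law of $|z|$ has no atoms. By (4.5),
\[
E\big[|z|^2e^{iw(\dot\phi)}\big]=(W_\phi\zeta,\zeta)=\exp\big(-\tfrac12\|\dot\phi-[\beta,\phi]\|_H^2\big),\qquad\phi\in\mathcal K .
\]
Thus $|z|^2\gamma$ is a centred Gaussian measure, absolutely continuous with respect to $\gamma$. It differs from $\gamma$. To see this, choose $Y\in\g$ with $[\beta,Y]\not\equiv0$, which is possible because $\g$ has no centre, and take $\phi$ equal to $Y$ near the support of $\beta$. Then
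\[
\|\dot\phi-[\beta,\phi]\|_H^2=\|\dot\phi\|_H^2+\|[\beta,Y]\|_H^2>\|\dot\phi\|_H^2 .
\]
By the Feldman--H\'ajek theorem and the accompanying formula for the density ([7, Chapter 6], [10, Chapter 2]), there are an orthonormal basis $\{u_i\}$ of $H$ and numbers $\lambda_i>0$ such that
\[
|z|^2=\prod_i\lambda_i^{-1}\exp\big(\tfrac12(1-\lambda_i^{-2})w(u_i)^2\big),
\]
the product converging almost surely to a positive limit. Some $\lambda_i$ differs from 1. The corresponding factor has no atoms and is independent of the others. Hence $|z|$ has no atoms, $S$ is uncountable, and $\M$ has type III$_1$. \qed

\bigskip
\centerline{\bf References}
\medskip
\begingroup\parindent0pt\parskip3pt

[1] S. Albeverio, B. K. Driver, M. Gordina and A. M. Vershik, Equivalence of the Brownian and energy representations. {\it J. Math. Sci.} 219 (2016), 612--630.

[2] S. Albeverio and R. H\o egh-Krohn, The energy representation of Sobolev--Lie groups. {\it Compositio Math.} 36 (1978), 37--51.

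[3] S. Albeverio, R. H\o egh-Krohn and D. Testard, Irreducibility and reducibility for the energy representation of the group of mappings of a Riemannian manifold into a compact semisimple Lie group. {\it J. Funct. Anal.} 41 (1981), 378--396.

[4] S. Albeverio, R. H\o egh-Krohn, D. Testard and A. M. Vershik, Factorial representations of path groups. {\it J. Funct. Anal.} 51 (1983), 115--131.

[5] H. Ando, On the local structure of the representation of a local gauge group. {\it Infin. Dimens. Anal. Quantum Probab. Relat. Top.} 13 (2010).

[6] D. Bell, Divergence theorems in path space III: hypoelliptic diffusions and beyond. arXiv:math/0702092 (2007).

[7] V. I. Bogachev, {\it Gaussian Measures}. American Mathematical Society, 1998.

[8] O. Bratteli and D. W. Robinson, {\it Operator Algebras and Quantum Statistical Mechanics 1}, 2nd edition. Springer, 1987.

[9] A. Connes, Une classification des facteurs de type III. {\it Ann. Sci. \'Ecole Norm. Sup.} 6 (1973), 133--252.

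[10] G. Da Prato and J. Zabczyk, {\it Stochastic Equations in Infinite Dimensions}. Cambridge University Press, 1992.

[11] B. K. Driver, A Cameron--Martin type quasi-invariance theorem for Brownian motion on a compact Riemannian manifold. {\it J. Funct. Anal.} 110 (1992), 272--376.

[12] B. K. Driver and B. C. Hall, The energy representation has no non-zero fixed vectors. In {\it Stochastic Processes, Physics and Geometry: New Interplays II}, CMS Conf. Proc. 29, American Mathematical Society, 2000.

[13] I. M. Gelfand, M. I. Graev and A. M. Vershik, Representations of the group of functions taking values in a compact Lie group. {\it Compositio Math.} 42 (1981), 217--243.

[14] R. S. Ismagilov, On unitary representations of the group $C_0^\infty(X,G)$, $G=SU_2$. {\it Math. USSR Sbornik} 29 (1976), 105--117.

[15] S. Janson, {\it Gaussian Hilbert Spaces}. Cambridge University Press, 1997.

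[16] Y. Shimada, On irreducibility of the energy representation of the gauge group and the white noise distribution theory. {\it Infin. Dimens. Anal. Quantum Probab. Relat. Top.} 8 (2005).

[17] A. M. Vershik, I. M. Gelfand and M. I. Graev, Representations of the group of smooth mappings of a manifold $X$ into a compact Lie group. {\it Compositio Math.} 35 (1977), 299--334.

[18] N. R. Wallach, On the irreducibility and inequivalence of unitary representations of gauge groups. {\it Compositio Math.} 64 (1987), 3--29.

\endgroup
\end{document}
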